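# The sharp constant in the BV–Ḣ⁻¹ interpolation inequality in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every periodic function of mean zero satisfies
$$\|u\|_{4/3}\le 3^{1/4}\,\|\nabla u\|_1^{1/2}\,\||\nabla|^{-1}u\|_2^{1/2}.$$
The constant is optimal in every dimension, and the extremals are exactly the one-dimensional square waves. This is the sharp form of the model inequality in Cinti and Otto's *Interpolation inequalities in pattern formation*. It implies that lamellae are optimal for the symmetric sharp-interface Ohta–Kawasaki energy in all dimensions, which was known up to dimension seven. We also find the sharp constants, for large values of the function, in the logarithmic and Wasserstein inequalities of Cinti and Otto.

## 1. Introduction

Let $\mathbb T$ be a flat torus of dimension $d\ge1$. Integrals are over $\mathbb T$ unless stated otherwise. For $u\in BV(\mathbb T)$, let $V(u)=\int|\nabla u|$ be the total variation. If $\int u=0$, put
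$$H(u)=\||\nabla|^{-1}u\|_2^2=\int|\nabla\phi|^2,\qquad -\Delta\phi=u .$$
We write $W_2$ for the quadratic Wasserstein distance on $\mathbb T$.

### Known results

Cinti and Otto [CO, Propositions 1.1–1.3] proved the following on $\mathbb R^d/\Lambda\mathbb Z^d$, with unspecified constants $C=C(d)$:
$$\int|u|^{4/3}\le C\,V(u)^{2/3}H(u)^{1/3},\tag{1.1}$$
$$\int|u|^{4/3}\ln^{1/3}\max\{u,e\}\le C\,V(u)^{2/3}H(u)^{1/3}\qquad(d=2,\ u\ge-1),\tag{1.2}$$
$$\int(\rho-C)_+^{1+\frac2{3d}}\le C\,V(\rho)^{2/3}W_2(\rho,1)^{2/3}.\tag{1.3}$$
Here $u$ has average $0$, and $\rho\ge0$ has average $1$.

Inequality (1.1) is originally due to Cohen, Dahmen, Daubechies and DeVore [CDDD]. The proof in [CO] uses a method of Ledoux [L1]. Ledoux [L2] extended (1.3) to other exponents and to non-negatively curved weighted manifolds; see also Bogachev, Shaposhnikov and Wang [BSW]. These works do not identify the optimal constants.

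To my knowledge, sharp results were available in two cases only.

* For $d=1$, (1.1) is a Landau–Kolmogorov inequality. Its best constant goes back to Arestov and Berdyshev [AB]; see [GP] for the line and the circle.
* Reggiani [R] recently proved that lamellae are optimal for the Ohta–Kawasaki and Yukawa energies when $2\le d\le7$, and classified the equality cases. His Ohta–Kawasaki theorem is equivalent to (1.1) with $C=3^{1/3}$ **for $u$ with values in $\{-1,1\}$ and $2\le d\le7$**. The proof uses radial comparison kernels and the two-valuedness of $u$, and [R] explains why it does not directly extend to $d\ge8$.

### New results

The main theorem removes both restrictions.

**Theorem 1.** *Let $\mathbb T$ be a flat torus of any dimension $d\ge1$. Let $u\in BV(\mathbb T)$ be real-valued, with $\int u=0$ and $H(u)<\infty$. Then*
$$\int|u|^{4/3}\le 3^{1/3}\,V(u)^{2/3}H(u)^{1/3}.\tag{1.4}$$
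*Equality holds if and only if $u=A\operatorname{sgn}\cos(k\cdot x+\vartheta)$ a.e., where $A,\vartheta\in\mathbb R$ and $k\neq0$ is a Fourier frequency of $\mathbb T$. In particular, the constant is optimal on every flat torus.*

The inequality of arithmetic and geometric means gives $JV+\gamma H\ge3(JV/2)^{2/3}(\gamma H)^{1/3}$, with equality exactly when $JV=2\gamma H$. Hence Theorem 1 has the following consequence, which is new for $d\ge8$.

**Corollary 2.** *Let $d\ge1$ and $J,\gamma>0$. Every $u\in BV(\mathbb T;\{-1,1\})$ of mean zero satisfies*
$$JV(u)+\gamma H(u)\ge\big(\tfrac94J^2\gamma\big)^{1/3}|\mathbb T| .$$
*Equality holds exactly for flat periodic stripes of width $(12J/\gamma)^{1/3}$, whenever these fit on $\mathbb T$.*

Inequalities (1.2) and (1.3) are designed to control high peaks, and we determine their sharp constants in that regime. For $M\ge1$, let $K(M)$ and $K'_d(M)$ be the least constants for which
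$$\int_{\{\rho>M\}}\rho^{4/3}\ln^{1/3}\rho\le K(M)\,V(\rho)^{2/3}H(\rho-1)^{1/3}\qquad(d=2),\tag{a}$$
$$\int_{\{\rho>M\}}\rho^{1+\frac2{3d}}\le K'_d(M)\,V(\rho)^{2/3}W_2(\rho,1)^{2/3}\qquad(d\ge1)\tag{b}$$
hold for all $\Lambda>0$ and all $\rho\in BV(\mathbb R^d/\Lambda\mathbb Z^d)$ with $\rho\ge0$ and average $1$.

**Theorem 3.** *As $M\to\infty$, $K(M)$ decreases to $1$ and $K'_d(M)$ decreases to $(d+2)^{1/3}/d$.*

We do not compute these two constants for finite $M$, and we do not treat the mixed inequality [CO, Proposition 1.4].

### Strategy for Theorem 1

Define
$$\operatorname{Def}(u)=\tfrac23V(u)+H(u)-\int|u|^{4/3}.$$
It suffices to prove $\operatorname{Def}\ge0$. Indeed, for $u\ne0$ and $A=V(u)/(3H(u))$, the inequality $\operatorname{Def}(Au)\ge0$ is (1.4), and the equality cases correspond.

A square wave of amplitude $A$ and stripe width $L$ has $V=2A|\mathbb T|/L$ and $H=A^2L^2|\mathbb T|/12$. So it gives equality in (1.4). Its deficit vanishes when $A=\lambda^3$ and $L=2/\lambda$, for any $\lambda>0$. The proof must therefore be exact at all scales $\lambda$ at once.

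On a positive stripe $\{|x_1|<1/\lambda\}$ of such a wave, the potential satisfies
$$w=\tfrac12\lambda(1-\sigma^2),\qquad|\nabla w|=\lambda^2\sigma,\qquad\sigma=\lambda|x_1| .$$
Thus the pair $(w,|\nabla w|)$ determines $\lambda$. We use this relation to assign a local scale to an arbitrary potential $w$, and we build a calibrating vector field from it. The potential solves a nonlinear elliptic equation, chosen so that the second-order errors have a sign by the integrated Bochner identity.

## 2. The calibration function

In this section $u,w\in\mathbb R$ and $q>0$ are independent variables. Put
$$\lambda=q+2|w|,\quad\sigma=\sqrt{q/\lambda},\quad z=\sigma^2,\quad S=\lambda^2\sigma,\quad g=\tfrac12(\sigma+\sigma^3),\quad\ell=1+4z-z^2 .$$
Then $0<g\le\sigma\le1$, $1\le\ell\le4$ and $2|w|=\lambda(1-z)$.

For $w\ge0$ write $\tau=u/\lambda^3=t^3$ with $t\in\mathbb R$, and define
$$\Psi(u,w,q)=\lambda^3P(\tau,\sigma),\qquad P(\tau,\sigma)=\tfrac23\sigma^3+\tfrac23\int_1^\tau\min\{1,\,g|y|^{-1/3}\}\,dy .$$
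Define continuous functions $m$ and $\beta$ as follows.

| case | range | $m$ | $\beta$ |
|---|---|---|---|
| I | $t\ge g$ | $t^2-1$ | $0$ |
| II | $-g\le t\le g$ | $g^2-1$ | $\frac23(g^3-t^3)$ |
| III | $t\le-g$ | $2g^2-1-t^2$ | $\frac43g^3$ |

Evaluating the integral gives, in all three cases,
$$P=\tfrac23\sigma^3+gm-\beta,\qquad P_\sigma=2z+\tfrac12(1+3z)m,\qquad 3(P-\tau P_\tau)=\sigma^3-\sigma+gm .$$
We have $\lambda_w=2$, $\lambda_q=1$, $\sigma_w=-\sigma/\lambda$ and $\sigma_q=(1-z)/(2\sigma\lambda)$. The chain rule therefore yields
$$0\le\Psi_u\le\tfrac23,\qquad\Psi_w=S\Big(-2+\tfrac12(1-z)m\Big),\qquad\Psi_q=\frac{\lambda^2\ell m}{4\sigma}.\tag{2.1}$$

For $w<0$ set $\Psi(u,w,q)=-\Psi(-u,-w,q)$, and let $t$, $m$, $\beta$ and the case be those of $(-u,-w,q)$. At $w=0$ we have $\sigma=g=1$. There $\Psi$ is odd in $u$, and $\Psi_w=-2q^2$ from both sides. Hence $\Psi$ is $C^1$ on $\mathbb R^2\times(0,\infty)$, and $0\le\Psi_u\le\frac23$ everywhere. Also $\Psi_q$ is locally Lipschitz, because $t^2$ enters $m$ only where $|t|\ge g>0$.

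Put $h=\Psi/q$, so that $qh_q=\Psi_q-h$. Since $|m|\le1+t^2$ and $0\le\beta\le\frac43\sigma^3$, there is an absolute constant $C$ with
$$|\Psi_w|\le C\sigma(\lambda^2+|u|^{2/3}),\qquad|h|+|qh_q|\le C\sigma^{-1}(\lambda^2+|u|^{2/3}).\tag{2.2}$$
Finally, define
$$Q=2uw-|u|^{4/3}-S^2-S\Psi_w+\tfrac32\big(h^2-q^2h_q^2\big).$$

**Lemma 4.** *For all $u,w\in\mathbb R$ and $q>0$,*
$$Q\ge\frac3{128}\,\frac{\lambda^4m^2}{z}\ge0,\qquad\lambda^4\le9\big(Q+|u|^{4/3}\big).$$

*Proof.* $Q$ is invariant under $(u,w)\mapsto(-u,-w)$, so assume $w\ge0$. We have $h^2-q^2h_q^2=\Psi_q(2h-\Psi_q)$ and
$$\lambda^{-2}(2h-\Psi_q)=\frac43\sigma+\frac{(3+z^2)m}{4\sigma}-\frac{2\beta}z .$$
Together with (2.1), this gives for $\tilde Q=Q/\lambda^4$
$$\tilde Q=(1-z)t^3-t^4+z+\tfrac12(1+3z)m+Bm^2-\frac{3\ell\beta}{4\sigma^3}\,m,\qquad B=\frac{3\ell(3+z^2)}{32z}.\tag{2.3}$$
Clearly $B\ge9/(32z)$. Also $B\ge\frac32$, because
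$$\ell(3+z^2)-16z=(1-z)^2(3+2z-z^2)\ge0 .$$
We claim that
$$\tilde Q+t^4\ge\frac B{12}m^2+\max\{g^4,t^4\}.\tag{2.4}$$

*Case I.* Here $t>0$, and (2.3) factors as
$$\tilde Q=Bm^2-(t-1)^2\big[t^2+t+\tfrac12+z(t+\tfrac12)\big].$$
The bracket is at most $(t+1)^2$. Hence $\tilde Q\ge(B-1)m^2\ge\frac B{12}m^2$.

*Case III.* Put $r=-t\ge g$. Then $-m=|m|=r^2+1-2g^2$, and (2.3) reads
$$\tilde Q=(1-r^4)-(1-z)(1+r^3)+Bm^2+\Big(\tfrac18\ell(1+z)^3-\tfrac12(1+3z)\Big)|m| .$$
Using $r^2=|m|-1+2g^2$ and $4g^2=z(1+z)^2$, one checks by expansion that
$$\begin{aligned}
1-r^4&=-m^2+(2-4g^2)|m|+4g^2(1-g^2),\\
4(1-g^2)&=(1-z)(4+3z+z^2),\\
\tfrac18\ell(1+z)^3-\tfrac12(1+3z)+2-4g^2&=\tfrac18(1-z)\big(12+(1-z^2)^2\big).
\end{aligned}$$
Therefore
$$\tilde Q=(B-1)m^2+(1-z)\Big[\tfrac18\big(12+(1-z^2)^2\big)|m|+g^2(4+3z+z^2)-1-r^3\Big].$$
The bracket is at least
$$\tfrac32|m|+4g^2-1-r^3\ \ge\ \tfrac12+\tfrac32r^2-r^3\ =\ 1-(r-1)^2(r+\tfrac12).$$
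This is positive for $r\le1$. For $r\ge1$ we have $r+\frac12\le\frac38(r+1)^2$ and $0\le r^2-1\le|m|$, so it is at least $-\frac38m^2$. In both cases $\tilde Q\ge(B-\frac{11}8)m^2\ge\frac B{12}m^2$.

*Case II.* Fix $\sigma$. Then $m$ is constant, and $\tilde Q+t^4$ is an affine function of $\tau\in[-g^3,g^3]$ by (2.3). By Cases I and III it is at least $\frac B{12}m^2+g^4$ at both endpoints, and hence on the whole interval.

This proves (2.4), and the first assertion follows. For the second, put $y=\max\{g^2,t^2\}$. In every case $|m|\ge1-y$. So (2.4) gives $\tilde Q+t^4\ge\frac18(1-y)_+^2+y^2\ge\frac19$. ∎

## 3. An auxiliary elliptic equation

Fix $u\in C^\infty(\mathbb T)$ with mean zero, and fix $\varepsilon\in(0,1)$. For $w\in\mathbb R$ and $p\ge0$ put
$$q=p+\varepsilon,\qquad\lambda_*=q+2\sqrt{w^2+\varepsilon^2},\qquad a(w,p)=q^{-1/2}\lambda_*^{3/2},\qquad c=-\frac{pa_p}a=\frac p{2q}-\frac{3p}{2\lambda_*}.$$
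Since $p<q<\lambda_*$, we have
$$-1\le c\le\tfrac12.\tag{3.1}$$
Moreover $\partial_p(pa)=a(1-c)>0$ and $pa\ge p^2$. So the relation
$$s=p\,a(w,p)\tag{3.2}$$
defines a smooth function $p=p(w,s)$ on $\mathbb R\times[0,\infty)$. With this $p$, and with $h,h_q$ evaluated at $(u(x),w,q)$, define
$$F(x,w,s)=p^2aa_w-3a\,(h+c\,p\,h_q).$$
This function is locally Lipschitz.

**Lemma 5.** *There is $w\in C^2(\mathbb T)$ with $\Delta w=F(x,w,|\nabla w|)$.*

*Proof.* Constants in this proof may depend on $u$, $\varepsilon$ and $\mathbb T$.

We have $F(x,w,0)=-3a\,h(u(x),w,\varepsilon)$. As $w\to+\infty$ with $q=\varepsilon$, both $\sigma$ and $t$ tend to $0$, uniformly in $x$. If $\sigma,t\le\frac12$, monotonicity of $P$ in $\tau$ gives
$$P\le P(\tfrac18,\sigma)=\tfrac23\sigma^3-\tfrac34g<0 .$$
The symmetry of $\Psi$ gives the opposite sign for $h$ as $w\to-\infty$. So there is $M>0$ with
$$F(x,M,0)>0>F(x,-M,0)\quad\text{for all }x.$$

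For $|w|\le M$ and $p\ge1$, both $a$ and $\lambda$ are comparable to $p$, and $s$ is comparable to $p^2$. The quantities $a_w$ and $1/\sigma$ are bounded there. By (2.2), $|F|\le C(1+s^{3/2})$ whenever $|w|\le M$.

Let $\bar w$ be the truncation of $w$ to $[-M,M]$. The map
$$\mathcal Kw=(1-\Delta)^{-1}\big[\bar w-F(x,\bar w,|\nabla w|)\big]$$
is continuous and compact on $C^1(\mathbb T)$, by the $W^{2,r}$ estimate with $r>d$.

Suppose $w=\eta\,\mathcal Kw$ with $\eta\in[0,1]$. Then $\nabla w$ is Hölder continuous, so $w\in C^2$ by Schauder theory. At a maximum point with $w>M$ we would have
$$0\ge\Delta w=w-\eta M+\eta F(x,M,0)>0,$$
which is impossible. The same argument applies at a minimum, so $|w|\le M$.

The Gagliardo–Nirenberg inequality $\|\nabla w\|_{2r}^2\le C\|w\|_\infty\|\nabla^2w\|_r$ now gives
$$\|w\|_{W^{2,r}}\le C\big(1+\|\nabla w\|_{2r}^{3/2}\big)\le C\big(1+\|w\|_{W^{2,r}}^{3/4}\big).$$
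Thus $w$ is bounded in $C^1$, uniformly in $\eta$. By the Leray–Schauder theorem [GT, Theorem 11.3], $\mathcal K$ has a fixed point. It satisfies $\bar w=w$, so it solves the equation. ∎

## 4. Proof of the inequality

Let $w$ be given by Lemma 5. Put $s=|\nabla w|$ and $p=p(w,s)$. Evaluate all quantities of Section 2 at $(u(x),w(x),q(x))$, where $q=p+\varepsilon$. Define
$$n=\frac{\nabla w}s,\qquad Y=\frac{\nabla w}a=pn,\qquad D=\operatorname{div}Y,\qquad E=n\cdot\nabla p,\qquad\theta=\frac pq=1-\frac\varepsilon q .$$
The functions $p$ and $Y$ are Lipschitz. On $\{s=0\}$ let $n$ be a fixed unit vector. Almost everywhere on that set $\nabla^2w$, $\nabla p$ and $\nabla Y$ vanish. The pointwise formulas below therefore hold a.e. on all of $\mathbb T$.

**Step 1: the equation.** Taking the divergence of $\nabla w=aY$ gives $\Delta w=a(D-cE)+p^2aa_w$. So the equation for $w$ says
$$D+3h=c\,(E-3ph_q).\tag{4.1}$$

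**Step 2: Bochner's identity.** Let $\Pi=I-n\otimes n$ and $b=\Pi\nabla p$. Let $G=a^{-1}\Pi\,\nabla^2w\,\Pi$, which is a symmetric matrix. Differentiating (3.2) and using $\Pi\nabla w=0$ gives
$$\Pi\,\nabla^2w\,n=\Pi\nabla s=a(1-c)\,b .$$
With the convention $(\nabla Y)_{ij}=\partial_jY_i$, we have $\nabla Y=n\otimes\nabla p+a^{-1}\Pi\nabla^2w$. Hence
$$\nabla Y=E\,n\otimes n+Z,\qquad Z=n\otimes b+(1-c)\,b\otimes n+G .$$
By (3.1), $1-c\in[\frac12,2]$, and so $1+(1-c)^2\le4(1-c)$. Consequently
$$\operatorname{tr}\big((\nabla Y)^2\big)=E^2+2(1-c)|b|^2+|G|^2\ge E^2+\tfrac12|Z|^2 .$$
Every periodic Lipschitz field satisfies $\int(\operatorname{div}Y)^2=\int\operatorname{tr}((\nabla Y)^2)$. Therefore
$$\int(D^2-E^2)\ge\tfrac12\int|Z|^2.\tag{4.2}$$

**Step 3: calibration.** The Lipschitz field $hY$ satisfies
$$\operatorname{div}(hY)=h_uY\cdot\nabla u+\theta s\Psi_w+ph_qE+hD .$$
Since $|h_uY|=\theta\Psi_u\le\frac23$, integration over $\mathbb T$ gives
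$$\tfrac23V(u)\ge\int\big(-\theta s\Psi_w-ph_qE-hD\big).$$
Completing squares,
$$-ph_qE-hD=\tfrac16(D^2-E^2)+\tfrac32(h^2-p^2h_q^2)+\tfrac16\big[(E-3ph_q)^2-(D+3h)^2\big].$$
The last bracket is nonnegative, by (4.1) and $|c|\le1$. We also have $p\le q$ and
$$H(u)=\int(2uw-s^2)+\int|\nabla(w-\phi)|^2 .$$
Combining these facts with (4.2) and the definition of $Q$, we obtain
$$\operatorname{Def}(u)\ge\int\Big(|\nabla(w-\phi)|^2+\tfrac1{12}|Z|^2+Q-(s^2-S^2)-(\theta s-S)\Psi_w\Big).\tag{4.3}$$

**Step 4: the regularization error.** We have $s/S=\theta(\lambda_*/\lambda)^{3/2}$, where $1\le\lambda_*/\lambda\le1+2\varepsilon/q$ and $\varepsilon/q\le1$. Hence, with absolute constants,
$$|s-S|+|\theta s-S|\le C\varepsilon S/q.\tag{4.4}$$
Now use (2.2), the identity $S\sigma/q=\lambda$, and Lemma 4:
$$|s^2-S^2|+|(\theta s-S)\Psi_w|\le C\varepsilon\lambda\big(\lambda^2+|u|^{2/3}\big)\le C_0\,\varepsilon\big(1+Q+|u|^{4/3}\big).$$
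The constant $C_0$ is absolute. For $C_0\varepsilon\le\frac12$, (4.3) becomes
$$\operatorname{Def}(u)+C_0\varepsilon\int\big(1+|u|^{4/3}\big)\ \ge\ \int\Big(|\nabla(w-\phi)|^2+\tfrac1{12}|Z|^2+\tfrac12Q\Big).\tag{4.5}$$
The right side is nonnegative. Letting $\varepsilon\to0$ proves $\operatorname{Def}(u)\ge0$ for smooth $u$.

Mollification increases neither $V$ nor $H$. Fatou's lemma therefore extends the inequality to every $u$ in Theorem 1. This proves (1.4). ∎

*Remark.* On a closed connected Riemannian manifold,
$$\int(\operatorname{div}Y)^2=\int\operatorname{tr}((\nabla Y)^2)+\int\operatorname{Ric}(Y,Y),$$
and nothing else in the proof for smooth $u$ changes. So (1.4) also holds for smooth mean-zero functions whenever $\operatorname{Ric}\ge0$.

## 5. The equality cases

We saw in Section 1 that square waves give equality. Conversely, suppose $u\ne0$ and $\operatorname{Def}(u)=0$.

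Let $u_j$ be mollifications of $u$. Then $u_j\to u$ in $L^{4/3}$ and in $\dot H^{-1}$, and $\operatorname{Def}(u_j)\to0$. Apply Sections 3 and 4 to $u_j$ with $\varepsilon_j\to0$, and mark the resulting objects with the index $j$. By (4.5),
$$\nabla w_j\to\nabla\phi\ \text{ in }L^2,\qquad Z_j\to0\ \text{ in }L^2,\qquad Q_j\to0\ \text{ in }L^1 .$$
By Lemma 4, $\lambda_j$ is bounded in $L^4$, and hence so is $w_j$. Pass to a subsequence along which $w_j\to w=\phi+\text{const}$ in $H^1$, and along which $u_j$, $w_j$, $\nabla w_j$ and $Q_j$ converge a.e.

**Step 1: pointwise limits.** Let $q(x)\ge0$ be the unique solution of
$$q\,(q+2|w|)^3=|\nabla w|^2,$$
and put $\lambda=q+2|w|$. At a.e. point the sequence $p_j$ is bounded, since $p_j^2\le s_j$. By (3.2), each of its limit points solves the equation for $q$. Hence $q_j\to q$ and $\lambda_j\to\lambda$ a.e.

At a.e. point where $w\ne0$ we have $\lambda>0$ and $1-z_j\to2|w|/\lambda>0$. Lemma 4 gives $m_j\to0$ there. In Cases II and III one has $|m|\ge1-g^2\ge1-z$. So Case I holds for large $j$, and $t_j\to1$. Thus
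$$u=\lambda^3\operatorname{sgn}w\quad\text{a.e. on }\{w\ne0\}.\tag{5.1}$$
Let $N_j$ be the set where $w_j=0$ or Case I fails. We have also shown that $\mathbf 1_{N_j}\to0$ a.e. on $\{w\ne0\}$.

**Step 2: $\lambda$ is constant.** Put
$$R_j=Q_j^{1/2}+|Z_j|+\varepsilon_j^{1/2}\lambda_j^{3/2},$$
so that $R_j\to0$ in $L^2$. We drop the index $j$ in the following pointwise estimates, where $C=C(d)$.

For $w\ge0$ we have $3h-2S=3\lambda^2(gm-\beta)/z$. By (2.1), Lemma 4 and symmetry,
$$|\Psi_q|\le CR,\qquad|h|\le C(S+R),\qquad|3h-2S\operatorname{sgn}w|\le C(R+S\mathbf 1_N).$$
Also $(1-\theta)S=\varepsilon S/q\le\varepsilon^{1/2}\lambda^{3/2}\le R$. In particular $|s-S|\le CR$, by (4.4).

Insert $D=E+\operatorname{tr}Z$ and $ph_q=\theta(\Psi_q-h)$ into (4.1). This gives
$$(1-c)(E+3h)=-3c(1-\theta)h-3c\theta\Psi_q-\operatorname{tr}Z .$$
By (3.1) it follows that $|E+3h|\le CR$. Finally,
$$\nabla\lambda=b+(E+2s\operatorname{sgn}w)\,n,\qquad|b|\le|Z| .$$
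Restoring the index, we conclude that
$$|\nabla\lambda_j|\le C\big(R_j+|\nabla w_j|\,\mathbf 1_{N_j}\big).$$
The right side tends to $0$ in $L^2$, by Step 1 and because $\nabla w=0$ a.e. on $\{w=0\}$. The a.e. convergence and the $L^4$ bound give $\lambda_j\to\lambda$ in $L^2$. So the limit $\lambda$ is constant. It is positive, since $u\ne0$.

**Step 3: rigidity.** This step is in the spirit of the rigidity argument for Modica's gradient bound [CGS]. Replace $w$ by $\lambda^{-1}w(\cdot/\lambda)$ on the dilated torus, and rescale $u=-\Delta w$ accordingly. We may then assume $\lambda=1$, so that
$$|\nabla w|^2=1-2|w|.\tag{5.2}$$
In particular $\{w=0\}$ is a null set, and (5.1) gives $-\Delta w=u=\operatorname{sgn}w$. Hence $w\in W^{2,r}$ for all finite $r$. So $w\in C^1$, and (5.2) holds everywhere. Since $\Delta w\ne0$ a.e., we have $\nabla w\ne0$ a.e.

Differentiating (5.2) gives $\nabla^2w\,n=-(\operatorname{sgn}w)\,n$ a.e., where $n=\nabla w/|\nabla w|$. On the other hand,
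$$\int|\nabla^2w|^2=\int(\Delta w)^2=|\mathbb T| .$$
So all other eigenvalues of $\nabla^2w$ vanish a.e. It follows that $\nabla n=\Pi\nabla^2w/|\nabla w|=0$ on
$$\Omega=\{x\in\mathbb R^d:|w(x)|<\tfrac12\},$$
which is an open set of full measure.

On a component $U$ of $\Omega$, the field $n$ equals a constant unit vector $\nu$. The continuous function
$$f=(\operatorname{sgn}w)\big(1-\sqrt{1-2|w|}\big)$$
has gradient $\nu$ on $U$, so $f=\nu\cdot x+f_0$ there. We have $|f|<1$ on $U$ and $|f|=1$ on $\partial U$. Thus $U$ is open and relatively closed in the slab $\{|\nu\cdot x+f_0|<1\}$, and so it equals that slab.

Disjoint slabs are parallel. Since $\Omega$ has full measure, their closures tile $\mathbb R^d$. The function $w$ vanishes exactly on their mid-planes, which are spaced $2$ apart, and it changes sign across each one. Hence $u=\operatorname{sgn}\cos(\frac\pi2\nu\cdot x+\vartheta)$. Periodicity makes the wave vector a frequency of the torus. This completes the proof of Theorem 1. ∎

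## 6. Proof of Theorem 3

The notation of Sections 2–5 is no longer in use. Let $\omega_d$ be the volume of the unit ball, and put
$$\alpha=\frac2{3d},\qquad\iota=d\,\omega_d^{1/d},\qquad\kappa=\frac d{d+2}\,\omega_d^{-2/d}.$$
A ball of volume $v$ has perimeter $\iota v^{1-1/d}$, and its second moment about its centre is $\kappa v^{1+2/d}$. Note that $\iota^2\kappa=d^3/(d+2)$, and that $\iota^2=4\pi$ when $d=2$. Both $K$ and $K_d'$ are nonincreasing in $M$.

### Lower bounds

For (a), take $\rho=A\mathbf 1_B$ on the unit torus, where $B$ is a disc of area $1/A$ and $A\to\infty$. The left side is $(A\ln A)^{1/3}$, and $V^2=4\pi A$. The Green function is $-\frac1{2\pi}\ln|x|+O(1)$ near $0$, so $H=\frac1{4\pi}\ln A+O(1)$. Hence $K(M)\ge1$.

For (b), fix a small ball of volume $v$ and let $\rho=1$ outside it. Inside, let $\rho=A$ on the concentric ball of volume $v/A$, and $\rho=0$ elsewhere. For large $A$ the left side is $vA^\alpha$, while
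$$V=\iota v^{1-1/d}A^{1/d}+O(1),\qquad W_2^2\le\kappa v^{1+2/d}.$$
Letting $A\to\infty$ gives $K_d'(M)\ge(\iota^2\kappa)^{-1/3}=(d+2)^{1/3}/d$.

### Upper bounds

We treat both cases together, with the following notation.

* In case (a), $\mathcal N=H(\rho-1)$ and $k(\rho)=\frac1{4\pi}\ln\rho$.
* In case (b), $\mathcal N=W_2^2(\rho,1)$ and $k(\rho)=\kappa$.

We show that for small $\delta>0$ and $M\ge M(\delta,d)$,
$$(1-C\delta)\int_{\{\rho>M\}}\big(\iota^2k(\rho)\big)^{1/3}\rho^{1+\alpha}\le\tfrac23V+\tfrac13\mathcal N,\tag{6.1}$$
where $C=C(d)$. Optimizing over dilations of the torus replaces the right side by $V^{2/3}\mathcal N^{1/3}$, and the theorem follows.

By mollification and Fatou's lemma we may assume that $\rho$ is smooth. We may also assume $\Lambda\ge1$. Indeed, passing to a multiple of the period preserves the volume averages of the left side and of $V$, and does not increase that of $\mathcal N$.

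**Step 1: localized isoperimetry.** As in [L1, CO], we use a length scale that depends on the level. For $\mu\ge\delta M$, let $L(\mu)$ be the largest number of the form $2^{-i}\Lambda$, $i\in\mathbb Z$, not exceeding $\delta^{-1}\mu^{-\alpha}$. For large $M$ we have $L(\mu)\le\delta$. Put $E_\mu=\{\rho>\mu\}$.

Given a translate of the dyadic grid, let $I_\mu(x)$ be its cube of side $L(\mu)$ containing $x$. Applying the Euclidean isoperimetric inequality in each cube $I$ of that size gives
$$\iota\int_{E_\mu}|E_\mu\cap I_\mu(x)|^{-1/d}dx\le\sum_I\operatorname{Per}(E_\mu\cap I).$$
The average of the right side over all translates is at most $\operatorname{Per}(E_\mu)+2d|E_\mu|/L(\mu)$. Integrate in $\mu$ and use the coarea formula. We find a translate for which
$$\iota\int_{\delta M}^\infty\!\int_{E_\mu}|E_\mu\cap I_\mu(x)|^{-1/d}dx\,d\mu\le V+4d\delta\int_{\{\rho>\delta M\}}\rho^{1+\alpha}\le V+C\delta(V+\mathcal N).$$
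The last step holds for large $\delta M$, by (1.4) in case (a) and by (1.3) in case (b).

For $x$ with $\rho(x)>M$, put
$$I(x)=I_{\delta\rho(x)}(x),\qquad m(x)=\int_{I(x)}\rho .$$
If $\delta\rho(x)<\mu<\rho(x)$, then $I_\mu(x)\subset I(x)$. So the integral of $|E_\mu\cap I_\mu(x)|$ over these $\mu$ is at most $m(x)$. Jensen's inequality in $\mu$ now yields
$$(1-\delta)^{1+1/d}\,\iota\int_{\{\rho>M\}}\rho^{1+1/d}m^{-1/d}\le V+C\delta(V+\mathcal N).\tag{6.2}$$

**Step 2: the nonlocal term.** Let $\mathcal G=\{\rho>M,\ m\ge\rho^{1/3-\delta}\}$. We claim that
$$\mathcal N\ge(1-C\delta)\int_{\mathcal G}k(\rho)\,\rho\,m^{2/d}.\tag{6.3}$$

*Case (a).* Write $\rho(B)=\int_B\rho$ for discs $B\subset\mathbb R^2$, with $\rho$ extended periodically. We use a decomposition of Fefferman–de la Llave type [FL]:
$$H(\rho-1)=\frac1{2\pi^2}\int_0^\infty\!\int_{\mathbb T}\big(\rho(B_r(y))-\pi r^2\big)^2dy\,\frac{dr}{r^3}.$$
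It follows from Parseval's identity and the formula
$$\int_0^\infty|\widehat{\mathbf 1_{B_r}}(\xi)|^2\,\frac{dr}{r^3}=\frac{2\pi^2}{|\xi|^2},$$
which is Plancherel's theorem for $\mathbf 1_{B_1}$ in polar coordinates.

For $X,X'\ge0$ we have $(X-X')^2\ge X(X-2X')_+$. Hence Fubini's theorem gives
$$H(\rho-1)\ge\frac1{2\pi^2}\int_{\mathcal G}\rho(x)\int_0^\infty\!\int_{B_r(x)}\big(\rho(B_r(y))-2\pi r^2\big)_+dy\,\frac{dr}{r^3}\,dx .$$
Let $r_0=\operatorname{diam}I(x)\le\sqrt2\,\delta^{-4/3}\rho(x)^{-1/3}$. Keep only those $r$ and $y$ for which
$$r_0/\delta\le r\le\big(\delta m(x)/2\pi\big)^{1/2},\qquad y\in B_{(1-\delta)r}(x).$$
Then $I(x)\subset B_r(y)$, so the innermost integrand is at least $(1-\delta)m(x)$. Thus
$$H(\rho-1)\ge\frac{(1-\delta)^3}{4\pi}\int_{\mathcal G}\rho\,m\,\ln_+\frac{\delta^3m}{2\pi r_0^2}.$$
For large $M$, the logarithm is at least $(1-2\delta)\ln\rho$ on $\mathcal G$. This proves (6.3) in case (a).

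*Case (b).* Let $I^i$ be the maximal cubes in the family $\{I(x):x\in\mathcal G\}$, and let $m_i=\int_{I^i}\rho$. These cubes are disjoint, their sides are at most $\delta$, and $m_i\ge1$. Moreover
$$\int_{\mathcal G}\rho\,m^{2/d}\le\sum_i m_i^{1+2/d}.$$

Any transport plan from $\rho$ to $1$ sends the mass in $I^i$ to a measure of mass $m_i$ and density at most $1$. By comparison with a ball, the second moment of that measure about the centre of $I^i$ is at least $\kappa m_i^{1+2/d}$. By Minkowski's inequality, this part of the plan costs at least
$$m_i\big(\sqrt\kappa\,m_i^{1/d}-\sqrt d\,\delta\big)^2\ge(1-C\delta)\,\kappa\,m_i^{1+2/d}.$$
Summing over $i$ proves (6.3) in case (b).

**Step 3: conclusion.** On $\mathcal G$, the inequality of arithmetic and geometric means gives
$$\tfrac23\iota\,\rho^{1+1/d}m^{-1/d}+\tfrac13k(\rho)\,\rho\,m^{2/d}\ge\big(\iota^2k(\rho)\big)^{1/3}\rho^{1+\alpha}.$$
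On $\{\rho>M\}\setminus\mathcal G$, the first term alone is at least $\frac23\iota\rho^{1+\alpha+\delta/d}$. This exceeds the right side when $M$ is large. Adding $\frac23$ of (6.2) to $\frac13$ of (6.3) gives (6.1). ∎
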